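# Obstacle problems with an M-matrix need only Θ(log 1/ε) linear solves

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the linear complementarity problem with a nonsingular M-matrix and lower and upper bounds. It includes non-negative quadratic programming with M-matrices, discrete obstacle problems, optimal stopping and Dynkin games. The best known bound on the number of linear solves was Õ(n^{1/3}), for symmetric matrices and one-sided bounds. We give an iteration with one solve per step that converges linearly at a universal rate, independent of the dimension, the conditioning and the data. Thus O(log 1/ε) solves suffice. We prove a matching lower bound for deterministic algorithms. Consequently the problem can be solved in nearly linear time without symmetry, and in nearly linear work and polylogarithmic depth with symmetry. The method resembles a stabilised linearisation scheme developed for degenerate parabolic equations.

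## 1. Introduction

Vector inequalities and absolute values are componentwise. We write ‖·‖ for the maximum norm and its operator norm, **1** for the all-ones vector, and $z^+=\max(z,0)$.

Throughout, $A\in\mathbb R^{n\times n}$ is a nonsingular M-matrix: $A_{ij}\le0$ for $i\ne j$, and $A^{-1}\ge0$. Put $\kappa=\|A\|\,\|A^{-1}\|$. Given $q\in\mathbb R^n$ and a nonempty, possibly unbounded box $[l,u]$, we seek $x^*$ with

$$
l\le x^*\le u,\qquad s^*=Ax^*+q,\qquad s_i^*>0\Rightarrow x_i^*=l_i,\qquad s_i^*<0\Rightarrow x_i^*=u_i. \tag{P}
$$

The solution exists and is unique because all principal minors of $A$ are positive [BP, FP]. The *one-sided* case is $l=0$, $u=\infty$. There are two main examples.

- If $A$ is symmetric, (P) is the minimisation of $\frac12x^\top Ax+q^\top x$ over the box. This covers monotone discretisations of obstacle problems.
- Let $A=I-P$ and $q=-r$, where $P$ is substochastic with spectral radius below 1. Then (P) is the equation $x=\min(u,\max(l,r+Px))$ for the value of a Dynkin game. For $u=\infty$ it is an optimal stopping problem.

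A **solve** means solving a linear system with matrix $A_{JJ}+D$, where $J\subseteq\{1,\dots,n\}$ and $D\ge0$ is diagonal. Steps of policy iteration, active set methods and interior point methods have this form. We ask how many solves (P) requires.

### 1.1 Previous results

**Number of solves.** Chandrasekaran's method [Ch] needs at most $n$ solves in the one-sided case, and policy iteration needs $O(n)$ [BMZ]. Pivoting methods also handle two-sided bounds; see [PaH]. For the primal-dual active set method [HIK] on obstacle problems, Papadopoulos and Hintermüller [PH] prove that nodes leave the obstacle one layer at a time. They observe that the iteration count doubles with each mesh refinement.

Interior point methods need Õ(√n) solves [KMY], after a diagonal scaling if $A$ is nonsymmetric. See [MVV] for recent bounds for wider matrix classes. Vladu [V] obtained Õ(n^{1/3}) for the symmetric one-sided problem, and also for symmetric M-matrix scaling. Liu, Sidford and Tu [LST] recently reduced the count for *scaling* to polylogarithmic. They point out that their key ingredient fails for the quadratic problem, and leave a deeper understanding of the two problems open. To my knowledge, Õ(n^{1/3}) is still the best bound for the quadratic problem.

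**Time and depth.** Chen, Peng and Wang [CPW] solve the one-sided problem for a graph Laplacian with $m$ edges (ℓ₂ flow diffusion) in time $O(m\log^8n\log(1/\varepsilon))$. Vladu notes that it is unclear how far their method parallelises. His own method has depth Õ(n^{1/3}) and work Õ(n^{1/3} nnz(A)). Symmetric two-sided problems can be solved sequentially in almost linear time by convex-cost flow [CKL+]. I know of no earlier nearly linear bound for nonsymmetric $A$.

### 1.2 New results

**Theorem 1 (universal rate).** Let $x^0=-A^{-1}q$. If $A\mathbf 1\ge0$, the iteration of Section 4 uses one solve per step and satisfies

$$\|x^k-x^*\|\le 3\cdot0.99^k\,\|x^0-x^*\|\qquad\text{for all }k\ge0.$$

For an arbitrary nonsingular M-matrix, after one additional solve, the same holds with $3\kappa$ in place of 3.

The one-sided case has a better rate and allows a nonlinear term. Let $b_i:[0,\infty)\to\mathbb R$ be continuous, nondecreasing and concave, and write $b(x)=(b_i(x_i))_i$. Consider

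$$x\ge0,\qquad F(x):=Ax+b(x)\ge0,\qquad x^\top F(x)=0. \tag{C}$$

Call $x$ *feasible* if the two inequalities hold.

**Theorem 2 (rate 3/4).** Let $A\mathbf 1\ge0$. Problem (C) has a unique solution $x^*$. Given $\delta>0$ and a feasible $x$ with $\|x-x^*\|\le\delta$, one solve produces a feasible $x'$ with $\|x'-x^*\|\le\frac34\delta$.

For the lower bound, an algorithm knows $n$ and $q$ and accesses $A$ only by *queries*. A query is a solve or a product $y\mapsto Ay$. Each step of our iterations uses at most three queries.

**Theorem 3 (optimality).** For each $k$ there are $n$ and $q$ with the following property. For every deterministic algorithm making $k$ queries, there is a matrix $A=I-N$ with $N\ge0$ and $\|N\|\le\frac12$ such that the one-sided problem has its solution in $[0,1]^n$ and the algorithm's error is at least $\frac12\,96^{-k-1}$.

So the deterministic query complexity is Θ(log 1/ε), and the lower bound holds already for $\kappa\le3$.

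**Theorem 4 (time and depth).** Suppose we are given an upper bound on the condition number, also denoted $\kappa$, and a number $B\ge\max\{\varepsilon,\ \|q\|/\|A\|,\ \operatorname{dist}(0,[l,u])\}$. With high probability, one can compute $x\in[l,u]$ with $\|x-x^*\|\le\varepsilon$ in

$$\operatorname{nnz}(A)\cdot\operatorname{polylog}(n\kappa B/\varepsilon)$$

arithmetic operations. If $A$ is symmetric, this work bound is achieved with depth $\operatorname{polylog}(n\kappa B/\varepsilon)$.

This removes the factor $n^{1/3}$ from both the work and the depth in [V], and it allows upper bounds. It also solves optimal stopping problems and Dynkin games on arbitrary sparse Markov chains in nearly linear time. For discount factor $\gamma$, the dependence on $1/(1-\gamma)$ is polylogarithmic.

Section 7 extends the method to arbitrary monotone nonlinearities, at the cost of one more logarithm.

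### 1.3 Related methods

Smeets, Mitra, Pop and Sonner [SMPS], building on [MP], linearise degenerate diffusion equations as follows.

1. Split the problem into a linear elliptic equation and a pointwise nonlinear relation.
2. Keep the first exact. Replace the second by a line whose slope is stabilised using a known $L^\infty$ bound on the error.
3. Control the new error in $L^\infty$ by the maximum principle.

Their contraction estimate requires a nondegenerate relation. Complementarity is as degenerate as possible, since its graph has only horizontal and vertical pieces. We follow them in controlling the error by the maximum principle. Our step has a similar form, but we take the stabilising slope to be *the residual divided by the error radius*, and shrink the radius geometrically.

This slope is related to Patankar's positivity-preserving linearisation [Pa] and to the weights $s_i/x_i$ of affine scaling. The fixed-accuracy results of Goldberg and Chen [GC] for optimal stopping suggested that dimension-free progress might be possible. A maximum-norm analysis is also central to [LST].

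## 2. Preliminaries

We use the standard fact [BP] that $A_{JJ}+D$ is a nonsingular M-matrix and

$$0\le(A_{JJ}+D)^{-1}\le(A^{-1})_{JJ}. \tag{1}$$

**Lemma 5.** Let $z\in\mathbb R^n$.

(a) *Maximum principle.* If $(Az)_i\le0$ whenever $z_i>0$, then $z\le0$.

(b) *Kato's inequality.* If $\sigma\in\{\pm1\}$ and $\sigma z_i=|z_i|$, then $(A|z|)_i\le\sigma(Az)_i$.

*Proof.* (a) Let $J=\{i:z_i>0\}$. Since $A_{JJ^c}z_{J^c}\ge0$, we have $A_{JJ}z_J\le(Az)_J\le0$. By (1), $z_J\le0$, so $J$ is empty.

(b) The vector $|z|-\sigma z$ is nonnegative and vanishes at $i$. Hence the $i$th entry of its image under $A$ is nonpositive. ∎

**Scaling.** Let $w=A^{-1}\mathbf 1$ and $W=\operatorname{diag}(w)$. Since $A_{ii}w_i\ge1$, we have $\|A\|^{-1}\le w_i\le\|A^{-1}\|$. The substitution $x=W\tilde x$ turns (P) into a problem of the same form with matrix $AW$, whose row sums equal 1. Moreover,

$$(AW)_{JJ}+D=(A_{JJ}+DW_{JJ}^{-1})\,W_{JJ}, \tag{2}$$

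so a solve for $AW$ is a solve for $A$. As $\max w/\min w\le\kappa$, the second part of Theorem 1 follows from the first.

In Sections 3 and 4 we assume $A\mathbf 1\ge0$.

## 3. One obstacle: proof of Theorem 2

The point $A^{-1}(-b(0))^+$ is feasible. Let $x^*$ minimise $\mathbf 1^\top x$ over the closed feasible set. If both $x_i^*>0$ and $F_i(x^*)>0$, then lowering $x_i^*$ slightly would preserve feasibility. So $x^*$ solves (C).

Now let $x^*$ be any solution and $x$ any feasible point. If $x_i^*>x_i$, then $F_i(x^*)=0\le F_i(x)$, and so

$$(A(x^*-x))_i\le b_i(x_i)-b_i(x_i^*)\le0.$$

Lemma 5(a) gives $x^*\le x$. This proves uniqueness. It also shows that the iteration can start from any feasible $x$ with any $\delta\ge\|x\|$.

**The step.** Put $\eta=\delta/2$, $s=F(x)$ and $J=\{i:x_i>\eta\}$. For $i\in J$ let

$$d_i=\frac{b_i(x_i)-b_i(x_i-\eta)}{\eta}\ge0.$$

Define $p$ by

$$p_i=0\quad(i\notin J),\qquad (Ap)_i+\Big(d_i+\frac{s_i}{\eta}\Big)p_i=s_i\quad(i\in J), \tag{3}$$

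and set $x'=x-p$. For the linear problem, $b\equiv q$ and $d=0$.

**Feasibility.** Let $M$ be the matrix of the system on $J$. Since $A_{JJ}\mathbf 1\ge0$, we have $0\le s_J\le M(\eta\mathbf 1)$. By (1), $0\le p\le\eta\mathbf 1$. Hence $x'\ge0$.

For $i\notin J$ we have $(Ap)_i\le0$, so $F_i(x')\ge s_i\ge0$. For $i\in J$, concavity gives $b_i(x_i-p_i)\ge b_i(x_i)-d_ip_i$. Therefore

$$F_i(x')\ge s_i-(Ap)_i-d_ip_i=s_ip_i/\eta\ge0.$$

**Progress.** Let $e=x-x^*$, so that $0\le e\le2\eta\mathbf 1$. We claim that

$$z:=e-\eta\mathbf 1-2p\le0.$$

Suppose $z_i>0$. Then $x_i\ge e_i>\eta$, so $i\in J$. Also $p_i<\eta/2$. Since $e_i>\eta$, concavity gives $b_i(x_i)-b_i(x_i^*)\ge d_ie_i$. Using $F(x^*)\ge0$ and (3), we get

$$(Ae)_i\le s_i-d_ie_i,\qquad 2(Ap)_i=2s_i\Big(1-\frac{p_i}{\eta}\Big)-2d_ip_i\ge s_i-2d_ip_i.$$

Thus $(Az)_i\le-d_i(e_i-2p_i)\le0$, and Lemma 5(a) proves the claim.

The claim says $p\ge\frac12(e-\eta\mathbf 1)$. Since $x'$ is feasible,

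$$0\le x'-x^*=e-p\le\tfrac12(e+\eta\mathbf 1)\le\tfrac34\delta\,\mathbf 1.\qquad∎$$

**Example.** Discretise the time step of [SMPS] with lumped masses $m_i$ and a stiffness matrix that is a nonsingular M-matrix with nonnegative row sums. In the variable $x=\Phi(\text{density})$ it reads $F(x)=0$, where

$$b_i(t)=m_i\big(h_i\Phi^{-1}(t)-\rho_i\big),$$

$h_i>0$, and $\rho\ge0$ is the previous density. This is equivalent to (C), because $x\ge0$ and $x_i=0$ force $F_i(x)\le0$. The porous medium and biofilm functions $\Phi$ are convex, so $b_i$ is concave. Theorem 2 therefore gives rate 3/4 in the degenerate case, uniformly in the mesh.

## 4. Two obstacles: proof of Theorem 1

With two obstacles the multiplier has both signs, and the monotone argument above is not available. We instead approach the box from outside.

### 4.1 The iteration

Let $x^0=-A^{-1}q$, $s^0=0$ and $R=\operatorname{dist}(x^0,[l,u])\le\|x^0-x^*\|$. If $R=0$, then $x^0=x^*$. Otherwise put $\eta_k=0.99^kR/5$. At step $k$, define $p^k$ by

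$$
\begin{cases}
p_i^k=-\eta_k&\text{if }x_i^k<l_i-3\eta_k\quad(i\text{ is low}),\\[2pt]
p_i^k=\eta_k&\text{if }x_i^k>u_i+3\eta_k\quad(i\text{ is high}),\\[2pt]
(Ap^k)_i+\dfrac{|s_i^k|}{2\eta_k}\,p_i^k=\dfrac{s_i^k}{2}&\text{otherwise}\quad(i\text{ is free}).
\end{cases}\tag{4}
$$

Set $x^{k+1}=x^k-p^k$ and $s^{k+1}=s^k-Ap^k$. Then $s^k=Ax^k+q$ for all $k$.

Whatever the vector $s^k$ is, the solution of (4) satisfies

$$\|p^k\|\le\eta_k. \tag{5}$$

Indeed, if $p_i^k>\eta_k$, then $i$ is free and $(A(p^k-\eta_k\mathbf 1))_i\le(Ap^k)_i\le0$. So Lemma 5(a) gives $p^k\le\eta_k\mathbf 1$. The lower bound is symmetric.

The sign pattern of $A$ and $A\mathbf 1\ge0$ also give, for any vector $p$,

$$\|p\|\le\eta\ \text{ and }\ p_i=\pm\eta\quad\Longrightarrow\quad\pm(Ap)_i\ge0. \tag{6}$$

### 4.2 Convergence

We prove a statement that also covers inexact solves.

**Proposition 6.** Let $\eta_k=0.99^k\eta_0$ with $\eta_0>0$. Let $(x^k,s^k)$, $0\le k\le K$, be vectors, and put $p^k=x^k-x^{k+1}$. Define low, high and free indices as in (4). Assume:

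- **(A1)** $s^0=0$, $\operatorname{dist}(x^0,[l,u])\le5\eta_0$, and $\|p^k\|\le\eta_k$.
- **(A2)** At low indices, $p_i^k=-\eta_k$ and $s_i^{k+1}\ge s_i^k$. At high indices, $p_i^k=\eta_k$ and $s_i^{k+1}\le s_i^k$.
- **(A3)** At free indices, $s_i^{k+1}=\frac12\big(s_i^k+|s_i^k|\,p_i^k/\eta_k\big)$.
- **(A4)** $\|Ax^k+q-s^k\|\le\xi$ for all $k$, where $2\xi\|A^{-1}\|\le\eta_K$.

Then $\|x^k-x^*\|\le15\eta_k$ for all $k\le K$.

By (4)–(6), the exact iteration satisfies these assumptions with $\xi=0$. Since $15\eta_k=3R\cdot0.99^k$, Theorem 1 follows.

The idea of the proof is as follows. A multiplier $s_i^k$ can grow in size only when its sign is opposite to that of the error, which is the favourable sign in Kato's inequality. By the time the error changes sign, the multiplier has decayed exponentially. A weighted time average of the absolute errors therefore obeys a maximum principle.

*Proof.* Put $v^k=x^k-x^*$ and $h^k=v^k/\eta_k$. Define nonnegative vectors

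$$
Z_i^k=|s_i^k|\exp\!\big(\operatorname{sgn}(s_i^k)\,h_i^k\big),\qquad
G_i^k=\begin{cases}|s_i^k|&\text{if }s_i^kv_i^k<0,\\0&\text{otherwise,}\end{cases}\qquad
H^k=\frac14\sum_{j=0}^k\Big(\frac34\Big)^{k-j}|v^j|.
$$

**Step 1: $\operatorname{dist}(x^k,[l,u])\le5\eta_k$ for all $k$.**

Suppose this holds at step $k$. A low or high coordinate moves towards its interval by $\eta_k$. A free coordinate starts within $3\eta_k$ of its interval and moves by at most $\eta_k$. So the new distance is at most $4\eta_k\le5\eta_{k+1}$.

**Step 2: two Kato inequalities.**

Fix $i$ and choose $\sigma\in\{\pm1\}$ with $\sigma v_i^k=|v_i^k|$. If $s_i^kv_i^k<0$, then $\sigma s_i^k=-G_i^k$. Otherwise $G_i^k=0$ and $|s_i^k|\le Z_i^k$. In both cases $\sigma s_i^k\le Z_i^k-G_i^k$.

By (A4), $\|Av^k-(s^k-s^*)\|\le\xi$. Lemma 5(b) then gives

$$(A|v^k|)_i\le Z_i^k-G_i^k-\sigma s_i^*+\xi.$$

In particular,

$$A|v^k|\le Z^k-G^k+|s^*|+\xi\mathbf 1. \tag{7}$$

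If $s_i^*>0$, then $x_i^*=l_i$, so $v_i^k\ge-5\eta_k$ by Step 1. Likewise, $s_i^*<0$ implies $v_i^k\le5\eta_k$. Hence $|v_i^k|>5\eta_k$ forces $\sigma s_i^*=|s_i^*|$, and

$$(A|v^k|)_i\le Z_i^k-|s_i^*|+\xi\qquad\text{whenever }|v_i^k|>5\eta_k. \tag{8}$$

**Step 3: if $k<K$ and $\|v^k\|\le15\eta_k$, then**

$$5Z^{k+1}\le3Z^k+G^{k+1}. \tag{9}$$

By (A1), $\|h^{k+1}\|\le16/0.99<17$. Fix $i$. If $s_i^{k+1}=0$, there is nothing to prove. By symmetry we may assume $s_i^{k+1}>0$.

Suppose $i$ is low at step $k$. Then $x_i^{k+1}<l_i-2\eta_k$, so $h_i^{k+1}<-2$. Thus $G_i^{k+1}=s_i^{k+1}$ and

$$Z_i^{k+1}\le e^{-2}G_i^{k+1}\le G_i^{k+1}/5.$$

Otherwise put $y=p_i^k/\eta_k=h_i^k-0.99\,h_i^{k+1}$, which lies in $[-1,1]$. Then

$$s_i^k>0\qquad\text{and}\qquad s_i^{k+1}\le\tfrac12(1+y)\,s_i^k.$$

For free $i$ this follows from (A3). For high $i$ it follows from (A2), with $y=1$. Using $1+y\le e^y$, we obtain

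$$Z_i^{k+1}\le\tfrac12s_i^k\exp(y+h_i^{k+1})=\tfrac12Z_i^k\exp(0.01\,h_i^{k+1})\le\tfrac12e^{0.17}Z_i^k\le\tfrac35Z_i^k.$$

This proves (9).

**Step 4: the inequality**

$$AH^k\le-Z^k+|s^*|+\xi\mathbf 1 \tag{10}$$

**implies $\|v^k\|\le15\eta_k$.**

Consider

$$z=|v^k|+H^k-14\eta_k\mathbf 1-2\xi A^{-1}\mathbf 1.$$

Suppose first that $|v_i^k|\le5\eta_k$. By (A1), $|v_i^j|\le5\eta_k+\sum_{t=1}^{k-j}\eta_{k-t}$ for $j\le k$. Exchanging the order of summation gives

$$H_i^k\le5\eta_k+\eta_k\sum_{t\ge1}\Big(\frac{0.75}{0.99}\Big)^t=8.125\,\eta_k.$$

So $z_i\le0$ at such an index.

At every other index, adding (8) and (10) cancels both $Z_i^k$ and $|s_i^*|$. Hence

$$(Az)_i\le2\xi-14\eta_k(A\mathbf 1)_i-2\xi\le0.$$

By Lemma 5(a), $z\le0$. Therefore $\|v^k\|\le14\eta_k+2\xi\|A^{-1}\|\le15\eta_k$.

**Step 5: induction.**

For $k=0$, (10) follows from (7), because $Z^0=G^0=0$. Suppose (10) holds for some $k<K$. Steps 4 and 3 give (9). Since $H^{k+1}=\frac34H^k+\frac14|v^{k+1}|$, inequalities (10), (7) and (9) yield

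$$AH^{k+1}\le\tfrac14\big(-3Z^k+Z^{k+1}-G^{k+1}\big)+|s^*|+\xi\mathbf 1\le-Z^{k+1}+|s^*|+\xi\mathbf 1.$$

So (10) holds for all $k\le K$, and Step 4 finishes the proof. ∎

## 5. Time and depth: proof of Theorem 4

We use the following known result.

**Fact 7.** Let $M$ be a nonsingular $n\times n$ M-matrix. Given $\bar\kappa\ge\|M\|\|M^{-1}\|$, a vector $r$ and $\theta\in(0,1)$, one can compute $y$ with $\|My-r\|\le\theta\|r\|$, with high probability, in $\operatorname{nnz}(M)\operatorname{polylog}(n\bar\kappa/\theta)$ operations. For symmetric $M$ this can be done in depth $\operatorname{polylog}(n\bar\kappa/\theta)$.

The first claim is [AJSS, Theorem 2], with the solver of [CKK+] as its subroutine. The second combines the symmetric reduction in [AJSS] with the parallel solver of [PS]; see also [LST, Section 1]. Changing norms costs only factors polynomial in $n$ inside the logarithms. Residuals can be checked, so repetition reduces the failure probability as needed.

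**Preparation.** Rescale $A$ and $q$ so that $\|A\|=1$. Use Fact 7 to find $w$ with $\|Aw-\mathbf 1\|\le\frac12$. Then $\frac12\le w_i\le\frac32\kappa$. Put $W=\operatorname{diag}(w)$ and $\tilde A=AW$, so that

$$\tilde A\mathbf 1\ge\tfrac12\mathbf 1,\qquad\|\tilde A\|\le\tfrac32\kappa,\qquad\|\tilde A^{-1}\|\le2.$$

It suffices to solve the scaled problem to accuracy $\varepsilon/(2\kappa)$. Its box is within $2B$ of the origin.

Take $\eta_0=B$. Let $K=O(\log(2\kappa B/\varepsilon))$ be the least integer with $15\eta_K\le\varepsilon/(2\kappa)$, and put $\xi=\eta_K/4$. Compute $x^0$ with $\|\tilde Ax^0+q\|\le\xi/(K+1)$, and set $s^0=0$. Then $\|x^0\|\le2(B+\xi)\le3B$, so $x^0$ is within $5\eta_0$ of the scaled box.

**Inexact steps.** Let $\bar p$ be the exact solution of (4) for $\tilde A$ and the stored vectors $x^k,s^k$. Approximate its free coordinates to accuracy $\zeta$, clip them to $[-\eta_k,\eta_k]$, and keep the other coordinates exact. Call the result $p^k$. By (5), $\|p^k-\bar p\|\le\zeta$.

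Set $x^{k+1}=x^k-p^k$. Define $s^{k+1}$ by (A3) at free indices and by $s^k-\tilde Ap^k$ elsewhere. By (6), conditions (A1)–(A3) hold exactly.

The defect $\tilde Ax^k+q-s^k$ changes only at free indices, and there by at most

$$\Big(\|\tilde A\|+\frac{\|s^k\|}{2\eta_k}\Big)\zeta. \tag{11}$$

Rule (A3) never increases $|s_i|$, so $\|s^k\|\le\|\tilde A\|\sum_j\eta_j\le150\kappa B$. Hence some $\zeta=\varepsilon/\operatorname{poly}(\kappa B/\varepsilon)$ makes (11) at most $\xi/(K+1)$. Then (A4) holds, and Proposition 6 gives the required accuracy. Finally, undo the scaling and project onto the box, which does not increase the error.

**Cost.** By (2), each system has a matrix $A_{JJ}+D$, which is symmetric if $A$ is. Its norm is at most $\operatorname{poly}(\kappa B/\varepsilon)$, and its inverse has norm at most $\kappa$ by (1). Its right-hand side has norm $O(\kappa B)$. So Fact 7 applies with $\bar\kappa$ and $1/\theta$ polynomial in $\kappa B/\varepsilon$. All other operations are componentwise or are matrix-vector products. ∎

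**Objective values.** In the symmetric case, the objective at the output exceeds its minimum by at most $n(\|s^*\|\varepsilon+\frac12\|A\|\varepsilon^2)$. Theorem 4 therefore also gives the additive guarantee considered in [V].

For flow diffusion the matrix is a singular Laplacian $L$. As in [V], use $L+\lambda I$. This costs at most $\frac\lambda2\|x^*\|_2^2$ in the objective, where $x^*$ is any minimiser, and $1/\lambda$ enters our bounds only through logarithms.

## 6. The lower bound: proof of Theorem 3

We construct a resisting oracle in the sense of [NY]. Let $m$ be a multiple of 3. Call $z\in\{-1,0,1\}^m$ *balanced* if exactly $m/3$ of its entries equal 1. Write $\operatorname{dist}_1$ for distance in the $\ell_1$ norm.

**Lemma 8.** For each $k$ there is an $m$ with the following property. For every subspace $V\subseteq\mathbb R^m$ of dimension at most $k$ and every diagonal matrix $T$, some balanced $z$ satisfies

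$$\operatorname{dist}_1(z^+,\,V+\mathbb R\,Tz)\ge m/24.$$

*Proof.* For $(a,\lambda)\in V\times\mathbb R$ and $c\in\{-1,0,1\}$, put

$$f_i(c)=c^+-a_i-\lambda T_{ii}c,\qquad S(a,\lambda)=\{(i,c):|f_i(c)|\ge\tfrac14\}.$$

Since $f_i(1)+f_i(-1)-2f_i(0)=1$, this set contains at least one pair $(i,c)$ for every $i$.

The set is determined by the signs of the $6m$ affine functions $f_i(c)\pm\frac14$ on a space of dimension at most $k+1$. Counting faces of a hyperplane arrangement, at most $C_km^{k+1}$ different sets occur, where $C_k$ depends only on $k$.

Choose $z$ uniformly from $\{-1,0,1\}^m$. For a fixed such set $S$, the events $(i,z_i)\in S$ are independent and have probability at least $1/3$. By Hoeffding's inequality, the probability that fewer than $m/6$ of them occur is at most $e^{-m/18}$. Also, $z$ is balanced with probability at least $1/(m+1)$, because $m/3$ is the mode of the relevant binomial distribution.

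Take $m$ so large that $C_km^{k+1}e^{-m/18}<1/(m+1)$. Then some balanced $z$ has, for every $(a,\lambda)$, at least $m/6$ indices with $|f_i(z_i)|\ge\frac14$. ∎

**The instances.** Take $m$ from Lemma 8. Split the coordinates into blocks $0,\dots,k+1$ of size $m$. In the rest of this section, subscripts denote blocks. The only nonzero blocks of $N$ are

$$N_{j+1,j}=\frac{\mathbf 1\mathbf 1^\top+z_{j+1}g_j^\top}{4m},\qquad\|z_{j+1}\|\le1,\quad\|g_j\|\le1\qquad(0\le j\le k).$$

Thus $N\ge0$ and $\|N\|\le\frac12$. Fix a balanced $z_0$, and set

$$q_0=-z_0^+,\qquad q_{j+1}=\tfrac1{12}\,96^{-j}\,\mathbf 1.$$

The solution satisfies $x_0^*=z_0^+$ and $x_{j+1}^*=(N_{j+1,j}x_j^*-q_{j+1})^+$.

Suppose that, for all $j\le k$, the vector $z_j$ is balanced and $g_j^\top z_j^+=m/24$. Then $N_{j+1,j}z_j^+=\frac1{12}\mathbf 1+\frac1{96}z_{j+1}$, and induction gives

$$x_j^*=96^{-j}z_j^+\qquad(0\le j\le k+1). \tag{12}$$

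**The adversary.** Associate a vector $y$ with each query. For a product it is the input. For a solve it is the answer, extended by zero outside $J$. An answer stays correct under any change of $A$ within our family that preserves $Ay$. Let $V_j$ be the span of the $j$th blocks of the vectors $y$ so far.

After $t$ queries we maintain the following invariant.

1. The balanced vectors $z_0,\dots,z_t$ and the vectors $g_0,\dots,g_{t-1}$ are fixed, with $g_j^\top z_j^+=m/24$ for $j<t$.
2. All answers are correct for every completion in which $g_j\perp V_j$ for all $j\ge t$.
3. $\operatorname{dist}_1(z_t^+,V_t)\ge m/24$.

This holds for $t=0$. By item 3 and $\ell_1$–$\ell_\infty$ duality, we can fix $g_t\perp V_t$ with $\|g_t\|\le1$ and $g_t^\top z_t^+=m/24$.

If $t<k$, answer the next query as though $g_j=0$ for all $j>t$. It remains to choose $z_{t+1}$. For a solve with right-hand side $r$, extended by zero,

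$$y_0=T_0r_0,\qquad y_{j+1}=T_{j+1}(r_{j+1}+N_{j+1,j}y_j).$$

Here the $T_j$ are the blocks of the diagonal matrix that equals $(I+D)^{-1}$ on $J$ and zero elsewhere. Hence

$$y_{t+1}=a+\lambda T_{t+1}z_{t+1},$$

where $a$, $\lambda$ and $T_{t+1}$ do not depend on $z_{t+1}$. For a product the same holds with $T_{t+1}=0$.

Choose $z_{t+1}$ by Lemma 8, applied to $T_{t+1}$ and the space $V_{t+1}+\mathbb Ra$, which has dimension at most $k$. Give the resulting answer and enlarge the spaces $V_j$. The invariant now holds for $t+1$.

After $k$ queries, fix $g_k$ as above. Both $z_{k+1}=\mathbf 1$ and $z_{k+1}=-\mathbf 1$ are consistent with all answers. By (12), the two solutions lie in $[0,1]^n$ and are $96^{-k-1}$ apart. The output is at least half that far from one of them. ∎

## 7. Arbitrary monotone nonlinearities

Stefan problems and doubly degenerate equations have nonlinearities that are neither convex nor concave, and may jump. Let $A\mathbf 1\ge0$, and let each $b_i:\mathbb R\to\mathbb R$ be merely nondecreasing. Suppose $x^*$ satisfies

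$$y_i^*:=-(Ax^*)_i\in[\,b_i(x_i^*-),\ b_i(x_i^*+)\,]\qquad\text{for all }i.$$

**Theorem 9.** Suppose we are given $\delta_0\ge2\varepsilon$ and a point within $\delta_0$ of $x^*$. Put

$$\Lambda=\sup\{\|x+A^{-1}b(x)\|:\|x-x^*\|\le\delta_0\}.$$

A point within $\varepsilon$ of $x^*$ can be computed with $O(\log(\delta_0/\varepsilon))$ evaluations of $b$ and

$$O\big(\log(\delta_0/\varepsilon)\cdot\log(2+\min\{\kappa,\Lambda/\varepsilon\})\big)$$

solves.

*Proof.* We use proximity scaling, in the spirit of [HS]. Suppose $\|x-x^*\|\le\delta$, where $\varepsilon\le\delta\le\delta_0$. The vector $q=b(x)$ satisfies

$$x_i^*>x_i\Rightarrow y_i^*\ge q_i,\qquad x_i^*<x_i\Rightarrow y_i^*\le q_i. \tag{13}$$

Property (13) survives if each $q_i$ is clipped to the interval of radius $\|A\|\delta$ about $-(Ax)_i$, because that interval contains $y_i^*$. Taking the better of the clipped and unclipped choices gives

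$$\|x+A^{-1}q\|\le\min\{\kappa\delta,\Lambda\}. \tag{14}$$

Let $\bar x$ solve (P) with this $q$ and the box of radius $\delta/2$ about $x$. Put $z=x^*-\bar x-\frac\delta2\mathbf 1$. If $z_i>0$, then $x_i^*>x_i$ and $\bar x_i<x_i+\delta/2$. Hence $y_i^*\ge q_i$ and $(A\bar x+q)_i\ge0$. It follows that

$$(Az)_i\le-y_i^*-(A\bar x)_i\le0.$$

Lemma 5(a) and the symmetric argument give $\|\bar x-x^*\|\le\delta/2$.

By (14) and Theorem 1, $O(\log(2+\min\{\kappa,\Lambda/\delta\}))$ solves approximate $\bar x$ within $\delta/4$. This replaces $\delta$ by $3\delta/4$. Repeat until $\delta\le\varepsilon$. ∎

For discretisations that are stable in the maximum norm, with bounded data and a fixed nonlinearity, $\Lambda$ is bounded independently of the mesh. The count is then $O(\log^2(1/\varepsilon))$ on every mesh.

## 8. Scope

The constants have not been optimised, and no numerical experiments are reported. Our iterations do not follow the log-barrier central path, so the results do not bound the iteration count of the particular method analysed in [V]. Theorem 3 concerns deterministic algorithms and uses nonsymmetric matrices. I do not know whether the second logarithm in Theorem 9 is necessary.
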